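\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}

\title[A Non-Symmetric Hyperbolic Inverse Problem]{An Inverse Problem for Non-Symmetric Hyperbolic Operators on Complete Riemannian Manifolds}
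\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local source-to-solution map of $\partial_t^2+P$ determines a complete Riemannian manifold and the operator $P$, up to the natural gauge, for every smooth time independent operator $P$ of Laplace type on a complex vector bundle. No symmetry, geometric control condition or growth condition is assumed. Measurements of duration $2T$ determine exactly the part of the structure within distance $T$ of the observation set. In place of the Boundary Control method we use a mixed heat kernel of the two operators being compared. A Carleman estimate and an iteration force this kernel to concentrate on the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of a complete Riemannian manifold, and of a wave operator on it, from waves that are generated and recorded in one open set. Saksala and Shedlock \cite{SS} solved this problem for magnetic Schr\"odinger operators with real coefficients, and named non-symmetric operators as a case that their method does not reach. We remove the symmetry assumption and put no other assumption in its place. We also allow systems, and we identify what is determined by measurements of any given finite duration.

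The difficulty is the following. When two operators have the same data, one can map each wave of the first operator to the wave of the second one with the same source. For symmetric operators the Blagovestchenskii identity shows that this map preserves the $L^2$ norm, and the Boundary Control method (BC-method) rests on that fact. Without symmetry the map is not known a priori to be continuous between any two Sobolev spaces. We regularize it with the heat flow and study the resulting kernel directly.

\subsection{Problem Setting and the Main Result}

Let $(N,g)$ be a smooth, complete and connected Riemannian manifold without boundary, of dimension $n\ge1$. Let $E\to N$ be a smooth complex vector bundle of rank $r\geq1$. An operator $P$ on sections of $E$ is of \emph{Laplace type} if locally
\[
P=-g^{ab}(x)\partial_a\partial_b+B^a(x)\partial_a+C(x),
\]
where $B^a$ and $C$ are arbitrary smooth complex $r\times r$ matrices. Equivalently, $P=-\tr_g\nabla^2+V$ for a uniquely determined connection $\nabla$ and endomorphism $V$ of $E$ \cite[Proposition 2.5]{BGV}.

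Let $\cX\subset N$ be open and nonempty, and let $T\in(0,\infty]$. For $f\in C_0^\infty((0,2T)\times\cX;E)$ let $u^f$ solve
\[
(\partial_t^2+P)u=f\quad\text{in }(0,\infty)\times N,\qquad u|_{t=0}=\partial_tu|_{t=0}=0.
\]
The \emph{local source-to-solution map} is $\Lambda_{P,\cX}^{2T}f=u^f|_{(0,2T)\times\cX}$. We put
\[
N(T)=\{x\in N:\ d_g(x,\cX)<T\},
\]
so that $N(\infty)=N$. If $U$ is a smooth bundle isomorphism covering a diffeomorphism $\Phi$, we write $(U^*u)(x)=U_x^{-1}u(\Phi(x))$.

\begin{hypothesis}\label{hyp}
For $j\in\{1,2\}$ let $(N_j,g_j)$, $E_j$, $P_j$ and $\cX_j$ be as above, and let $T\in(0,\infty]$. There is a bundle isomorphism $U_0\colon E_1|_{\cX_1}\to E_2|_{\cX_2}$, covering a diffeomorphism $\phi\colon\cX_1\to\cX_2$, such that
\[
U_0^*\,\Lambda^{2T}_{P_2,\cX_2}=\Lambda^{2T}_{P_1,\cX_1}\,U_0^*.
\]
\end{hypothesis}

\begin{thm}\label{thm:main}
If Hypothesis \ref{hyp} holds, then $U_0$ has a unique extension to a bundle isomorphism $U\colon E_1|_{N_1(T)}\to E_2|_{N_2(T)}$ with $P_1U^*=U^*P_2$. If $\Phi\colon N_1(T)\to N_2(T)$ is the diffeomorphism covered by $U$, then
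\[
\Phi|_{\cX_1}=\phi,\qquad g_1=\Phi^*g_2,\qquad \nabla_1=U^*\nabla_2,\qquad V_1=U^*V_2.
\]
\end{thm}

\begin{rem}
The converse holds as well, so both the gauge and the set $N(T)$ are optimal. Indeed, by finite speed of propagation $u^f(t)$ is supported in $N(T)$ for $t\le T$, and the backward light cone of a point of $(T,2T)\times\cX$ stays over $N(T)$ down to time $T$.
\end{rem}

The operator of \cite{SS} is $\mathcal L_{g,A,V}=-\Delta_g-2i\langle A,d\,\cdot\rangle_g+id^*A+\langle A,A\rangle_g+V$, which corresponds to $\nabla=d+iA$. If $A$ and $V$ are complex and $\langle\cdot,\cdot\rangle_g$ is extended bilinearly, this is the general first order perturbation of $-\Delta_g$.

\begin{cor}\label{cor:scalar}
Let $P_j=\mathcal L_{g_j,A_j,V_j}$ with smooth complex $A_j$ and $V_j$. Suppose that Hypothesis \ref{hyp} holds with $T=\infty$ and $U_0^*f=f\circ\phi$. Then $\phi$ extends to an isometry $\Phi\colon N_1\to N_2$, and there is a smooth $\kappa\colon N_1\to\C\setminus\{0\}$ with
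\[
\kappa|_{\cX_1}=1,\qquad A_1=\Phi^*A_2+i\kappa^{-1}d\kappa,\qquad V_1=\Phi^*V_2.
\]
\end{cor}

For real coefficients $|\kappa|=1$, and we recover \cite[Theorem 1.1]{SS}. Since non-symmetric systems are allowed, the theorem also contains its own linearization with respect to the potential, at every background.

\begin{cor}\label{cor:linear}
Let $q$ be a smooth endomorphism of $E$. Suppose that for every $f\in C_0^\infty((0,2T)\times\cX;E)$ the solution of $(\partial_t^2+P)w=-qu^f$ with zero initial data vanishes in $(0,2T)\times\cX$. Then $q=0$ in $N(T)$.
\end{cor}

\begin{rem}
As in \cite{SS}, the equation has no term in $\partial_tu$, and the theorem does not extend verbatim to such terms. For $N=\R$, $\cX=(-1,0)$ and $b\in C_0^\infty((0,\infty))$, the operator $(\partial_t-\partial_x+b)(\partial_t+\partial_x)$ has the same data as $\partial_t^2-\partial_x^2$, because free waves from $\cX$ are annihilated by $\partial_t+\partial_x$ in $x>0$. We do not decide whether such terms can be recovered when $n\ge2$.
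\end{rem}

\subsection{Previous Literature}

The BC-method is due to Belishev \cite{Be} and Belishev and Kurylev \cite{BK}, and relies on Tataru's unique continuation theorem \cite{Ta}. The local source-to-solution problem on complete manifolds was solved for $P=-\Delta_g$ in \cite{HLOS} and for symmetric scalar operators in \cite{SS}. Kurylev, Oksanen and Paternain \cite{KOP} treated symmetric operators on Hermitian bundles over compact manifolds with boundary, in the sharp time. They point out that all uniqueness results known without symmetry need assumptions on the global geometry.

Non-symmetric operators were recovered from boundary data by Kurylev and Lassas \cite{KL1,KL2} and by Eskin \cite{Es}, under conditions of Bardos--Lebeau--Rauch type, which require every ray to meet the measurement set. The results of \cite{KKLO} assume exact controllability and convexity. Such control conditions fail, for instance, for a bounded observation set in $\R^n$, $n\geq2$. To our knowledge Theorem \ref{thm:main} is the first result of its kind for non-symmetric wave operators with no geometric hypothesis. In another direction, \cite{LLSSZ} studies symmetric operators with disjoint source and receiver sets, and Ylinen \cite{Y} has shown that uniqueness can fail for disjoint sets even if $P=-\Delta_g$.

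In method, the closest works are the recent solutions of the smooth anisotropic Calder\'on problem \cite{O1,O2,Cal}; see also \cite{CJLT}. The plan of continuing a mixed kernel into shrinking neighborhoods of the diagonal, and then comparing the operators by Taylor expansion, comes from this elliptic theory; see in particular \cite{Cal}. We use none of its results. Our data need not have a Laplace transform, since $T$ may be finite and the coefficients may be unbounded, so we cannot pass to a fixed frequency. The equation that we use for the mixed kernel goes back to Gelfand and Levitan \cite{GL} when $n=1$. Gaussian weights like ours are familiar from parabolic unique continuation \cite{Esc}, and the commutator argument is H\"ormander's.

\subsection{Outline of the Proof of Theorem \ref{thm:main}}

Section \ref{sec:prelim} collects the standard tools. The main work is in Section \ref{sec:local}, where we show that two operators whose short time data agree on one side of a hypersurface also agree on the other side (Theorem \ref{thm:local}).

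We first construct a kernel $H(t,x,y)$ that approximately solves the heat equation of $P_2$ in $x$ and the transposed heat equation of $P_1$ in $y$ (Proposition \ref{prop:mixed}). Initially we only know that $H$ is bounded by $\exp((R-|x-y|^2/8)/t)$ for some $R>0$. Two statements then feed each other. If the metrics differ by at most $R^{3/4}$, then $R$ can be replaced by $R^{21/20}$ (Proposition \ref{prop:gain}). If the bound holds for a small $R$, then the operators differ by at most $R^{3/4}$ (Proposition \ref{prop:compare}). The losses of domain are summable, and so the operators agree.

In Section \ref{sec:global} we continue this local identification along paths. The wave kernel shows that the continuation is single valued and injective.

\section{Preliminary Material}\label{sec:prelim}

\subsection{The Wave Kernel}

Energy estimates do not use the symmetry of the lower order terms. They give existence, uniqueness and unit speed of propagation for the Cauchy problem of $\partial_t^2+P$. As closed balls of $N$ are compact, no condition at infinity is needed.

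Let $S(t)f$ be the solution of the homogeneous equation with Cauchy data $(0,f)$. Then $S(t)$ is odd in $t$, commutes with $P$, and satisfies
\begin{equation}\label{eq:S}
\partial_tS(0)=I,\qquad \partial_t^3S(0)=-P,\qquad u^f(t)=\int_0^tS(t-s)f(s)\,ds.
\end{equation}
Its Schwartz kernel $W(t,x,y)$ solves $(\partial_t^2+P_x)W=(\partial_t^2+P'_y)W=0$, where the transpose $P'$ is again of Laplace type for $g$. By \eqref{eq:S}, Hypothesis \ref{hyp} says that $W_1=W_2$ on $(-2T,2T)\times\cX_1\times\cX_1$, after identification by $U_0$. It implies that $P_1U_0^*=U_0^*P_2$.

\subsection{Unique Continuation}

Smooth solutions of $(\partial_t^2+P)u=0$ have the local unique continuation property across every non-characteristic hypersurface. This is due to Tataru \cite{Ta}, and to \cite{EINT} for systems with scalar principal part; see also \cite[Section 2.3]{KOP}. Sweeping with the hypersurfaces $d_g(x,p)=\chi(t)$, $|\chi'|<1$, gives the following standard form.

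\begin{thm}\label{thm:uc}
Let $\rho$ be at most the injectivity radius at $p$, and let $u$ be a smooth solution of $(\partial_t^2+P)u=0$ in $\R\times B(p,\rho)$. If $u$ vanishes near $(-\tau,\tau)\times\{p\}$, then $u(t,x)=0$ whenever $x\in B(p,\rho)$ and $|t|+d_g(x,p)<\tau$.
\end{thm}

\subsection{Semiclassical Measures}\label{sub:measures}

We use the following facts about the semiclassical Weyl quantization $\Op_h$; see \cite[Chapters 4 and 5]{Zw}. Uniformly for symbols in a bounded subset of $C_0^\infty$, we have in the $L^2$ operator norm
\[
\Op_h(b)\Op_h(c)=\Op_h(bc)+O(h),\qquad [\Op_h(b),\Op_h(c)]=\tfrac hi\Op_h(\{b,c\})+O(h^2).
\]
If $w_k$ is a bounded sequence of vector valued $L^2$ functions and $h_k\to0$, there are a subsequence and a positive measure $\mu$ on phase space such that $(\Op_{h_k}(b)w_k,w_k)\to\int b\,d\mu$ for all scalar $b\in C_0^\infty$. If $h_k\nabla w_k$ is also bounded in $L^2$, then $|w_k|^2$ converges weakly to the projection of $\mu$ to the base.

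\section{Local Recovery of the Operator}\label{sec:local}

We write $x=(x',x_n)\in\R^n$. A Laplace type operator is in \emph{normal form} if $P+\partial_{x_n}^2$ contains no derivatives in $x_n$. By finite speed of propagation, the germ of $P$ at $0$ determines the germ of $W$ at $(0,0,0)$. This section is devoted to the following result.

\begin{thm}\label{thm:local}
Let $P_1,P_2$ be Laplace type operators in normal form, acting on $\C^r$-valued functions near $0\in\R^n$. Suppose that $W_1=W_2$ in the intersection of $\{x_n<0,\ y_n<0\}$ with a neighborhood of $(0,0,0)$. Then $P_1=P_2$ near $0$.
\end{thm}

The mixed kernel is built in Subsections \ref{sub:scale} and \ref{sub:mixed} and estimated in Subsections \ref{sub:carleman} and \ref{sub:gain}. We compare the operators in Subsection \ref{sub:compare} and run the iteration in Subsection \ref{sub:iteration}.

\subsection{Change of Scale}\label{sub:scale}

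In this section $g_j$ denotes the matrix $(g_j^{ab})$. By \eqref{eq:S} the operators agree for $x_n\le0$. After a linear change of $x'$ we have $g_1(0)=g_2(0)=I$.

Let $\nu\in(0,1]$ be a number that will be fixed in Subsection \ref{sub:iteration}. Put $B=B(0,10/\sqrt\nu)$ and $X=B\cap\{x_n<0\}$, and let $\chi\in C_0^\infty(\R^n)$ be real and equal to $1$ on $3B$. For small $D>0$ we replace $P_j$ by
\[
-\Delta+\chi(x)\big(D^2P_j(Dx,D^{-1}\partial_x)+\Delta\big).
\]
The new operators, still called $P_j$, are in normal form on $\R^n$ and satisfy
\begin{equation}\label{eq:data}
P_1=P_2\ \text{ in }\{x_n\le0\},\qquad W_1=W_2\ \text{ in }(-10,10)\times X\times X.
\end{equation}
The coefficients of $P_j+\Delta$ are supported in a fixed compact set and tend to $0$ in $C^\infty$ as $D\to0$. It suffices to prove that $P_1=P_2$ near $0$ for one value of $D$.

All statements below about the $P_j$ are made for sufficiently small $D$. \emph{Constants $C$ may depend on $\nu$ and on the original operators, but never on $D$.} A constant is \emph{universal} if it depends only on $n$ and $r$.

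\begin{lem}\label{lem:heat}
The kernel $H_j(t,x,y)$ of $e^{-tP_j}$ solves $(\partial_t+P_{j,x})H_j=(\partial_t+P'_{j,y})H_j=0$. There are universal exponents $p_\alpha$ such that, for $0<t\le3$ and all derivatives $\partial^\alpha$ in $(t,x,y)$,
\begin{align}
|\partial^\alpha H_j|&\le C_\alpha t^{-p_\alpha}e^{-|x-y|^2/5t},\label{eq:gauss}\\
|\partial^\alpha(H_1-H_2)|&\le C_\alpha e^{-16/t}\quad\text{on }X\times X,\label{eq:close}\\
\|e^{-tP_j}f-f\|_{L^\infty}&\le Ct\|f\|_{H^{n+2}}.\label{eq:identity}
\end{align}
\end{lem}

\begin{proof}
Energy estimates give $\|S_j(s)\|_{H^k\to H^k}\le C_k|s|e^{C_k|s|}$. We use Kannai's formula \cite{Ka},
\[
e^{-tP_j}=\int_0^\infty k_t(s)S_j(s)\,ds,\qquad k_t(s)=\frac{s\,e^{-s^2/4t}}{2\sqrt\pi\,t^{3/2}}.
\]
Since $k_t$ and $S_j$ are odd, integration by parts shows that composing the integral with $P_j$ on either side replaces $k_t$ by $-\partial_s^2k_t=-\partial_tk_t$. Together with $\int_0^\infty sk_t\,ds=1$ this verifies the formula and both equations. The formula also bounds $e^{-tP_j}$ uniformly on $H^n$, which gives \eqref{eq:identity}.

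For small $D$ waves have Euclidean speed at most $1.01$. Hence the norm of $P_j^le^{-tP_j}P_j^{l'}$ from $L^2(B(y,\sqrt t))$ to $L^2(B(x,\sqrt t))$ is at most $Ct^{-l-l'}e^{-|x-y|^2/5t}$. Interior elliptic estimates in both variables yield \eqref{eq:gauss}.

Finally, split the integral with a smooth cutoff that equals $1$ for $s\le9$ and is supported in $s<10$. The first parts agree on $X\times X$ by \eqref{eq:data}. The preceding argument shows that the kernels of the second parts are $O(e^{-16/t})$ with all derivatives.
\end{proof}

\subsection{Construction of the Mixed Heat Kernel}\label{sub:mixed}

Fix $a=10^{-4}$ and put $\mathcal Z_\tau(x)=\{(\tilde t,\tilde x):|\tilde t|<a\tau,\ |\tilde x-x|<2a\}$. The next lemma continues solutions of the heat equation a short way across $x_n=0$.

\begin{lem}\label{lem:extension}
There is a universal $L\in(0,a)$ with the following property. For $P\in\{P_2,P_1'\}$ and $0<\tau\le1$ there is an operator
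\[
\cE u(t,x)=\chi_0(x_n)u(t,x)+\int_{\mathcal Z_\tau(x)\cap\{\tilde x_n<0\}}k(x,\tilde t,\tilde x)\,u(t+\tilde t,\tilde x)\,d\tilde t\,d\tilde x,\qquad x_n<3L,
\]
where $\chi_0$ is a fixed smooth function supported in $(-\infty,0)$, such that:
\begin{enumerate}
\item $\cE u=u$ for $x_n<-L$;
\item the map $x\mapsto k(x,\cdot)\in L^2$ has $C^2$ norm at most $Ce^{a/\tau}$;
\item if $(\partial_t+P)u=0$ and $|\alpha|\le2$, then
\[
|\partial_x^\alpha(\cE u-u)(t,x)|\le Ce^{-5/\tau}\sup_{(\tilde t,\tilde x)\in\mathcal Z_\tau(x)}|u(t+\tilde t,\tilde x)|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We work near a point of $\{x_n=0\}$, which we translate to the origin. On $\mathcal Z=\{|t|<a\tau,\ |x|<a\}$ put
\[
\varphi=s\beta,\qquad \beta=-x_n+x_n^2-|x'|^2/10-t^2/\tau^2,\qquad s=\mu/\tau,
\]
where $\mu\ge600/a^2$ is a large universal constant. Then $|\varphi_t|\le s^2/\mu$ and $|\varphi_{tt}|=2s^3/\mu^2$. Split $e^\varphi(\partial_t-\nabla\cdot g\nabla)e^{-\varphi}$ into its symmetric part $\cS=-\nabla\cdot g\nabla-g(\nabla\varphi,\nabla\varphi)-\varphi_t$ and its antisymmetric part $\cA$. For $g=I$ and $w\in C_0^\infty(\mathcal Z)$,
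\begin{align*}
2\re(\cS w,\cA w)&=\int4\varphi_{xx}(\nabla w,\nabla\bar w)+\big(4\varphi_{xx}(\nabla\varphi,\nabla\varphi)+\varphi_{tt}\big)|w|^2\\
&\ge-\tfrac45s\|\nabla w\|^2+7s^3\|w\|^2.
\end{align*}
For the actual metric and small $D$, the lower bound holds with $-1$ and $6$ in place of $-\frac45$ and $7$. Also $\|\nabla w\|^2\le2s^2\|w\|^2+2\|\cS w\|\|w\|$. It follows that $\|(\cS+\cA)w\|^2\ge s\|\nabla w\|^2+s^3\|w\|^2$. After absorbing the lower order terms we get $\|e^\varphi u\|\le C\|e^\varphi(\partial_t+P)u\|$ for $u\in C_0^\infty(\mathcal Z)$.

Apply this to a solution $u$ multiplied by a cutoff that is supported in $\mathcal Z\cap\{x_n>-6L\}$ and equals $1$ where $|t|\le a\tau/2$, $|x|\le a/2$ and $x_n\ge-5L$. For small $L$ the derivatives of the cutoff are supported in the union of $\{\beta\le-a^2/50\}$ and the strip $-6L\le x_n\le-5L$, in which $\beta\le7L$. On the set $|t|\le L\tau$, $|x|\le5L$ we have $\beta\ge-6L$. Fix $L$ so small that also $6L\le a^2/100$ and $13\mu L\le a/2$. Interior parabolic estimates cost only powers of $\tau$, and we obtain
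\[
\|u(0,\cdot)\|_{H^{n+3}(B(0,4L))}\le C\big(e^{a/\tau}\|u\|_{L^2(\mathcal Z^-)}+e^{-5/\tau}\|u\|_{L^2(\mathcal Z)}\big),
\]
where $\mathcal Z^-=\mathcal Z\cap\{x_n<0\}$.

Therefore the map $(e^{a/\tau}u|_{\mathcal Z^-},e^{-5/\tau}u)\mapsto u(0,\cdot)$, defined on solutions, extends to an operator $\mathcal B\colon L^2(\mathcal Z^-)\oplus L^2(\mathcal Z)\to H^{n+3}(B(0,4L))$ of norm at most $C$. By the Sobolev and Riesz theorems, $u\mapsto\mathcal B(e^{a/\tau}u|_{\mathcal Z^-},0)$ has a kernel as in (2), and it satisfies (3) at $t=0$ in $B(0,4L)$. Translate this operator in time. Then patch the local operators, centered at a fine lattice in $\{x_n=0\}$, with the identity in $\{x_n<0\}$. We use for this a partition of unity whose member $\chi_0$ equals $1$ for $x_n\le-L$.
\end{proof}

From now on we use the variables and sets
\[
z=x-y,\qquad m=\frac{x+y}2,\qquad v(m)=m_n+\nu|m'|^2,\qquad \Omega_\lambda=\{m:\ m_n>-1,\ v(m)<\lambda\}.
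\]
For $0<\lambda\le L$ the set $\Omega_\lambda$ is a bounded neighborhood of $0$ on which $1\le|\nabla v|\le3$.

\begin{prop}\label{prop:mixed}
There is a matrix valued $C^2$ function $H(t,z,m)$ on $(0,1)\times\R^n\times\Omega_L$, vanishing for $|z|\ge2$, such that
\begin{align}
|(\partial_t+P_{2,x})H|+|(\partial_t+P'_{1,y})H|&\le Ce^{-(a+|z|^2/7)/t},\label{eq:H1}\\
|H|&\le Ce^{(4a-|z|^2/6)/t},\label{eq:H2}\\
|H|&\le Ct^{-p_0}e^{-|z|^2/5t}&&\text{if }m_n<0,\label{eq:H3}\\
|H-H_1|&\le Ce^{-a/t}&&\text{if }m_n<-\tfrac12.\label{eq:H4}
\end{align}
\end{prop}

\begin{proof}
Let $m\in\Omega_L$ and $|z|\le2$. All spatial points used below then lie in $B$. Let $\cE_x$ be an operator of Lemma \ref{lem:extension} for $P_2$, acting in $(t,x)$, and let $\cE_y$ be one for $P_1'$, acting in $(t,y)$. For each of them we allow any parameter $\tau\in\{1,\frac12,\frac14,\dots\}$ with $t/2<\tau<2t$. They commute, since they are convolutions in $t$, act on different spatial variables, and multiply matrices from opposite sides.

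Call the functions $\cE_xH_1$, defined for $x_n<3L$, and $\cE_yH_2$, defined for $y_n<3L$, \emph{candidates}. Write $\approx$ for equality up to an error that is $O(e^{-1/t})$ together with its derivatives of order at most two. Where $x_n,y_n<3L$, Lemmas \ref{lem:heat} and \ref{lem:extension} give
\[
\cE_xH_1\approx\cE_x\cE_yH_1\approx\cE_x\cE_yH_2=\cE_y\cE_xH_2\approx\cE_yH_2.
\]
The first function solves the equation in $y$ exactly, and the last one solves the equation in $x$ exactly. If $y_n\ge3L$, then $x_n<-L$, and every candidate defined there equals $H_1$, which solves both equations by \eqref{eq:data}. The case $x_n\ge3L$ is symmetric. So any two candidates are related by $\approx$ where both are defined, and each solves both equations up to $O(e^{-1/t})$.

By \eqref{eq:gauss}, the candidates and their first derivatives are bounded by
\[
Ct^{-C}\exp\Big(\frac{2a}t-\frac{(|z|-2a)_+^2}{5(1+2a)t}\Big)\le Ce^{(4a-|z|^2/6)/t}.
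\]
Patch them with a dyadic partition of unity in $t$ and a partition of unity in $z_n$, using $\cE_xH_1$ in $z_n<2L$ and $\cE_yH_2$ in $z_n>-2L$. Multiply the result by a cutoff in $z$ that equals $1$ for $|z|\le1$ and is supported in $|z|<2$. This defines $H$ and proves \eqref{eq:H2}. We also get \eqref{eq:H1}, since $4a-|z|^2/6\le-a-|z|^2/7$ for $|z|\ge1$, and $a+|z|^2/7<1$ for $|z|\le2$.

If $x_n<0$ and $y_n<3L$, then $\cE_yH_2\approx\cE_yH_1\approx H_1$. Thus all candidates are $\approx H_1$ where $x_n<0$. Likewise they are $\approx H_2$ where $y_n<0$. This gives \eqref{eq:H3}. If $m_n<-1/2$ and $|z|\le1$, then $x_n<0$ and \eqref{eq:H4} follows. For $|z|>1$ both terms in \eqref{eq:H4} are $O(e^{-a/t})$.
\end{proof}

We measure the size of $H$ by the norms
\[
\|H\|_{R,\lambda}=\big\|e^{(|z|^2/8-R)/t}H\big\|_{L^2((0,1)\times\R^n\times\Omega_\lambda)}.
\]
By \eqref{eq:H2} we have $\|H\|_{1,L}\le C$. The aim is to decrease $R$ to zero.

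\subsection{A Carleman Estimate for the Pair of Equations}\label{sub:carleman}

This subsection treats a rescaled model of the sum and the difference of the two equations in \eqref{eq:H1}. Let
\[
Q_s=\{(t,z,m):\ |t-1|<s/4,\ z\in\R^n,\ |m|<s\},\qquad \nabla_\eps=(\nabla_z,\eps\nabla_m),
\]
and $\jz=(1+|z|^2)^{1/2}$. For a matrix $\Gamma$ we write $\Gamma(\nabla,\nabla)=\sum\Gamma^{ab}\partial_a\partial_b$. Given $h,\eps>0$ and smooth real symmetric matrices $\Gamma_i(z,m)$, consider
\begin{align*}
\cH&=h\partial_t-h^2(I+\Gamma_1)(\nabla_\eps,\nabla_\eps),\\
\cM&=-h^2\big[(I+\Gamma_2)(\nabla_z,\nabla_m)+\Gamma_3(\nabla_z,\nabla_z)+\eps^2\Gamma_3(\nabla_m,\nabla_m)\big].
\end{align*}
The weight is
\[
\varphi=\frac{|z|^2}{8t}-G(\psi(m)-\log t),\qquad G(s)=c_0s+c_1e^s+\tfrac12c_2e^{2s},
\]
where $\psi$ is smooth and real, $c_i\ge0$ and $c_0+c_1+c_2=1$. Note that $G'>0$ and $G''\le2G'$. We call these data \emph{$K$-admissible} if $h\le1/K$ and there is a unit vector $\omega$ such that, in $Q_2$ and for $|\alpha|\le K$,
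\[
|\partial^\alpha\Gamma_1|+|\partial^\alpha\Gamma_2|+\jz|\nabla_z\Gamma_2|+\jz^{-1}|\partial^\alpha\Gamma_3|+|\partial^\alpha(\psi-\omega\cdot m)|\le1/K.
\]

\begin{lem}\label{lem:carleman}
For all $\eta>0$ and $\bar\eps\ge1$ there is an integer $K=K(n,r,\eta,\bar\eps)$ with the following property. Let the data be $K$-admissible and let $0<\eps\le\bar\eps$. Suppose that $u\in C^2(\overline{Q_2};\C^{r\times r})$ vanishes for large $|z|$, and that for some function $f\geq0$
\[
|\cH u|+|\cM u|\le h\big(|h\nabla_\eps u|+|u|+f\big).
\]
Then
\[
\|e^{\varphi/h}u\|_{L^2(Q_1)}\le\eta\big(\|e^{\varphi/h}u\|_{L^2(Q_2)}+\|\jz^4e^{\varphi/h}f\|_{L^2(Q_2)}\big).
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $K\to\infty$; we omit its index. Put $w=e^{\varphi/h}u$ and normalize $\|w\|_{L^2(Q_1)}=1$. The two norms on the right are then at most $1/\eta$. We may assume that $\eps$, $\omega$ and the $c_i$ converge. The limit of $\eps$ may be $0$. The conjugated operators $\cH_\varphi=e^{\varphi/h}\cH e^{-\varphi/h}$ and $\cM_\varphi=e^{\varphi/h}\cM e^{-\varphi/h}$ satisfy
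\begin{equation}\label{eq:conj}
|\cH_\varphi w|+|\cM_\varphi w|\le Ch\big(|h\nabla_\eps w|+\jz|w|+e^{\varphi/h}f\big).
\end{equation}
We first show that no mass escapes to infinity in phase space, and then that no point of phase space can carry mass.

\emph{Step 1: bounds for $zw$, $h\nabla_\eps w$ and $h\partial_tw$.} Since $-\varphi_t=|z|^2/8t^2+O(1)$ and $|\nabla_\eps\varphi|^2=|z|^2/16t^2+O(1)$, for large $K$ we have
\[
-\varphi_t-(I+\Gamma_1)(\nabla_\eps\varphi,\nabla_\eps\varphi)\ge|z|^2/50-C.
\]
Let $\chi=\chi(t,m)$ be a real cutoff supported in $|t-1|<1/2$, $|m|<2$. Integrate by parts in $\re(\cH_\varphi w,\chi^2\jz^{2k}w)$. The terms in which a derivative falls on a coefficient or a weight carry a factor $h$. Using \eqref{eq:conj} and the Cauchy--Schwarz inequality we obtain
\[
\int\chi^2\jz^{2k}\big(|h\nabla_\eps w|^2+\jz^2|w|^2\big)\le C_\chi\int_{\supp\chi}\jz^{2k}\big(|w|^2+e^{2\varphi/h}f^2\big).
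\]
Taking $k=0,\dots,4$ in turn, with nested cutoffs, we find that in $L^2(Q_s)$, for each $s<2$,
\begin{equation}\label{eq:energy}
\jz^5w,\ \jz^4h\nabla_\eps w=O(1),\qquad \cH_\varphi w,\ \cM_\varphi w=O(h).
\end{equation}
For $\chi\in C_0^\infty(Q_2)$ it follows that
\[
\|(h\partial_t-h^2\nabla_\eps\cdot\nabla_\eps)(\chi w)\|\le o(1)\|h^2\nabla_\eps^2(\chi w)\|+C_\chi.
\]
By Plancherel's theorem $h\partial_t(\chi w)$ is bounded in $L^2$.

\emph{Step 2: a bound for $h\nabla_mw$ that is uniform in $\eps$.} Let $\nabla=(\nabla_z,\nabla_m)$ and write $\cM=-h^2\mathbf A(\nabla,\nabla)$, where
\[
\mathbf A=\begin{pmatrix}\Gamma_3&\frac12(I+\Gamma_2)\\ \frac12(I+\Gamma_2)&\eps^2\Gamma_3\end{pmatrix}.
\]
Put $Y=\mathbf A\nabla\varphi$. The conjugate of $-h^2\nabla\cdot\mathbf A\nabla$ is $\cS+\cA$, with
\[
\cS=-h^2\nabla\cdot\mathbf A\nabla-Y\cdot\nabla\varphi,\qquad \cA=2hY\cdot\nabla+h\dv Y.
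\]
Let $\tilde w=\chi(t,m)w$ with a cutoff as above, and let $\Xi=(\Xi_z,\Xi_m)=h\nabla\tilde w$. In $[\cM_\varphi,\chi]$ the derivative $\nabla_m$ occurs only with a factor $\eps^2$. The $m$-component of $\dv\mathbf A$ is $O(1+\eps^2\jz)$. So \eqref{eq:energy} gives
\begin{equation}\label{eq:upper}
\|(\cS+\cA)\tilde w\|\le Ch(1+\|\Xi_m\|).
\end{equation}
On the other hand, integration by parts yields
\begin{align*}
\frac2h\re(\cS\tilde w,\cA\tilde w)=\re\int\Big[&4(\mathbf A\Xi)^i(\partial_iY^j)\bar\Xi_j-2(Y\cdot\nabla\mathbf A)(\Xi,\bar\Xi)\\
&+2Y\cdot\nabla(Y\cdot\nabla\varphi)|\tilde w|^2+2h\mathbf A(\Xi,\nabla\dv Y)\overline{\tilde w}\Big].
\end{align*}
The coefficient of $|\tilde w|^2$ is $O(\jz^5)$, and the other coefficients are $O(\jz^3)$. The $m$-component of $Y$ is $(I+\Gamma_2)z/8t+\eps^2\Gamma_3\nabla_m\varphi$. Since $\jz\nabla_z\Gamma_2\to0$, the terms quadratic in $\Xi_m$ add up to
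\[
\Big(\frac1{4t}+o(1)\Big)|\Xi_m|^2+O(\jz^3)|\eps\Xi_m|^2.
\]
By \eqref{eq:energy} the whole integral is therefore at least $\frac18\|\Xi_m\|^2-C$. Comparison with \eqref{eq:upper} shows that $\|\Xi_m\|$ is bounded.

\emph{Step 3: passage to the limit.} By \eqref{eq:energy} there is a compact subset of $\overline{Q_1}$ on which $|w|^2$ has integral at least $1/2$. Let $\chi\in C_0^\infty(Q_2)$ equal $1$ in an open neighborhood $O$ of this set, and let $\mu$ be a semiclassical measure of $\chi w$. By Steps 1 and 2, $\mu(T^*O)>0$.

The principal symbols of $\cM_\varphi$ and $\cH_\varphi$ converge in $C^\infty_{\mathrm{loc}}$ to
\[
p_1=-\zeta\cdot\theta,\qquad p_2=-(\sigma+\zeta\cdot\zeta+\eps^2\theta\cdot\theta),\qquad\text{where }(\sigma,\zeta,\theta)=\nabla_{t,z,m}\varphi-i\xi.
\]
Here $\xi$ is the real fiber variable, the products are bilinear, and $\eps$, $\omega$, $G$, $\varphi$ now denote the limits. Let $b_1,b_2\in\C$, put $p=b_1p_1+b_2p_2$, and let $b\in C_0^\infty(T^*O)$ be real. Let $\mathcal B$ be the quantization of $b$ times the corresponding combination of the symbols before the limit. By \eqref{eq:energy}, $\|\mathcal B\chi w\|=O(h)$. Hence $p_1=p_2=0$ on $\supp\mu\cap T^*O$. Moreover,
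\[
\int b^2\,\frac1i\{\bar p,p\}\,d\mu=\lim\frac1h\big(\|\mathcal B\chi w\|^2-\|\mathcal B^*\chi w\|^2\big)\le0.
\]
A direct computation gives $\frac1i\{\bar p,p\}=2\varphi''(Z,\bar Z)$, where $\varphi''$ is the Hessian in $(t,z,m)$ and
\[
Z=(Z_t,Z_z,Z_m)=b_1(0,\theta,\zeta)+b_2(1,2\zeta,2\eps^2\theta).
\]
Thus at any point of $\supp\mu\cap T^*O$ we have $\zeta\cdot\theta=0$, and $\varphi''(Z,\bar Z)\le0$ for all $b_1,b_2$.

\emph{Step 4: a positive direction.} At such a point $\re\zeta=z/4t$ and $\re\theta=-G'\omega$. In particular $|\theta|\ge G'$. We have
\[
\varphi''(Z,\bar Z)=\frac1{4t}\Big|Z_z-\frac{Z_t}tz\Big|^2-G''\Big|\omega\cdot Z_m-\frac{Z_t}t\Big|^2-G'\frac{|Z_t|^2}{t^2}.
\]
Now $Z_z-Z_tz/t=b_1\theta-2b_2\bar\zeta$. The condition $\zeta\cdot\theta=0$ says that $\theta$ and $\bar\zeta$ are orthogonal in $\C^n$. So the first term equals
\[
\frac1{4t}\big(|b_1|^2|\theta|^2+4|b_2|^2|\zeta|^2\big)\ge\frac{|b_2|}t\,|b_1||\zeta|\,|\theta|.
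\]
If $\omega\cdot\zeta=0$, take $b_1=1$ and $b_2=0$. Then $\varphi''(Z,\bar Z)=|\theta|^2/4t>0$. If $\omega\cdot\zeta\ne0$, take $b_2=3t/4$ and choose $b_1$ so that $\omega\cdot Z_m=1$. Then $\re(b_1\,\omega\cdot\zeta)=1+2\eps^2b_2G'\ge1$, so $|b_1||\zeta|\ge1$, and
\[
\varphi''(Z,\bar Z)\ge\tfrac34G'-\tfrac1{16}G''-\tfrac9{16}G'\ge\tfrac1{16}G'>0.
\]
Both cases contradict Step 3.
\end{proof}

\subsection{Improved Bounds for the Mixed Kernel}\label{sub:gain}

The next proposition replaces the constant $R$ by a function $e^{\psi(m)}$ that may be much smaller.

\begin{prop}\label{prop:gain}
For each $\bar\eps\ge1$ there are an integer $K$ and a number $\delta>0$, depending only on $n$, $r$ and $\bar\eps$, with the following property. Let $0<R_*\le R\le1$ and $0<\lambda\le L$, and let $\psi\in C^\infty(\Omega_\lambda)$ satisfy $e^\psi\ge R_*$. Assume that:
\begin{enumerate}
\item[(a)] $\|g_1-g_2\|_{C^K(\Omega_\lambda)}\le\delta\sqrt{R_*}$;
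\item[(b)] at each $m_0\in\Omega_\lambda\cap\{m_n\ge0\}$ with $e^{\psi(m_0)}\le R$, the number $\ell=1/|\nabla\psi(m_0)|$ lies in $[\sqrt R/\bar\eps,1]$, the ball $\overline B(m_0,2\ell)$ lies in $\Omega_\lambda$, and $|\partial^\alpha\psi|\le\delta\ell^{-|\alpha|}$ on this ball for $2\le|\alpha|\le K$.
\end{enumerate}
If $\lambda'\le\lambda$ and $2e^\psi\le R'$ in $\Omega_{\lambda'}$, then
\[
\|H\|_{R',\lambda'}\le CR_*^{-K}\big(1+\|H\|_{R,\lambda}\big).
\]
The constant $C$ and the required smallness of $D$ may depend on $\bar\eps$, but not on $\psi$, $R$, $R_*$, $R'$, $\lambda$ or $\lambda'$.
\end{prop}

\begin{proof}
Let $K\ge\max(2,p_0)$ be given by Lemma \ref{lem:carleman} for $\bar\eps$ and a universal $\eta$ chosen below. For $\iota>0$ put
\[
\sigma=\psi(m)-\log t,\qquad F(\sigma)=K\sigma+e^\sigma+\tfrac\iota2e^{2\sigma},\qquad w=e^{|z|^2/8t-F(\sigma)}H.
\]
Since $e^\sigma\ge R_*/t$, the last term of $F$ and \eqref{eq:H2} ensure that $w\in L^2((0,1)\times\R^n\times\Omega_\lambda)$.

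Call $(t,m)$ \emph{good} if
\[
m_n\ge0,\qquad t\le R/K,\qquad F(\sigma)-K\sigma\le R/t.
\]
We always have $e^{-K\sigma}\le(t/R_*)^K$. If the second or third condition fails, then $e^{-F}\le e^KR_*^{-K}e^{-R/t}$. If the first fails, we can use \eqref{eq:H3}. Hence the norm of $w$ over the points that are not good is at most $CR_*^{-K}(1+\|H\|_{R,\lambda})$.

Let $(t_0,m_0)$ be good, and let $\sigma_0$ be the value of $\sigma$ there. Then $e^{\psi(m_0)}\le R$, so (b) applies. Put
\[
h=1/F'(\sigma_0),\qquad \rho^2=t_0/h,\qquad \eps=\rho/2\ell.
\]
Then $h\le1/K$, $R_*\le\rho^2\le3R$ and $\eps\le\bar\eps$. Substitute $t=t_0\tilde t$, $z=\rho\tilde z$ and $m=m_0+\ell\tilde m$. Up to an additive constant, $|z|^2/8t-F$ becomes $\varphi/h$, where $\varphi$ is the weight of Subsection \ref{sub:carleman} built from $\psi(m_0+\ell\tilde m)-\psi(m_0)$. Moreover,
\[
\rho\nabla_x=\nabla_{\tilde z}+\eps\nabla_{\tilde m},\qquad \rho\nabla_y=-\nabla_{\tilde z}+\eps\nabla_{\tilde m}.
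\]
Multiply the two operators in \eqref{eq:H1} by $h^2\rho^2=ht_0$. Up to lower order terms, their mean is $\cH$ and their difference divided by $4\eps$ is $\cM$, with
\[
\Gamma_2=\frac{g_2(x)+g_1(y)}2-I,\qquad \Gamma_3=\frac{\ell}{2\rho}\big(g_2(x)-g_1(y)\big),\qquad \Gamma_1=\begin{pmatrix}\Gamma_2&2\eps\Gamma_3\\2\eps\Gamma_3&\Gamma_2\end{pmatrix}.
\]

We check that these data are $K$-admissible when $\delta$ and $D$ are small. For the weight this follows from (b) and Taylor's formula. For $\Gamma_1$ and $\Gamma_2$ it holds because $\ell,\rho\le2$, and $g_j-I$ has fixed compact support and tends to $0$ in $C^\infty$. For $\Gamma_3$ it follows from (a), $\rho\ge\sqrt{R_*}$ and
\[
\Gamma_3=\frac\ell{2\rho}(g_2-g_1)(m)+\frac\ell4\int_0^1\tilde z\cdot\big(\nabla g_2(m+\tfrac s2z)+\nabla g_1(m-\tfrac s2z)\big)\,ds.
\]
Since $\rho/\eps=2\ell\le2$, the lower order terms contribute at most $h(|h\nabla_\eps H|+|H|)$ for small $D$. So Lemma \ref{lem:carleman} applies with $f=Ce^{-|z|^2/7t}$.

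Let $Q_s(t_0,m_0)$ be the set $Q_s$ in the original variables. As $\rho^2\ge t_0$, the factor $\langle\tilde z\rangle^4$ is absorbed by the Gaussian, and we get
\begin{equation}\label{eq:box}
\int_{Q_1(t_0,m_0)}|w|^2\le2\eta^2\int_{Q_2(t_0,m_0)}\big(|w|^2+CR_*^{-2K}e^{-|z|^2/50}\big).
\end{equation}
By (b), $|\nabla\psi|$ varies by less than a factor $2$ on $B(m_0,2\ell)$ if $\delta$ is small. So two sets $Q_2(t_0,m_0)$ that meet have comparable dimensions. Choose a maximal family of good centers for which the sets $Q_{1/10}$ are disjoint. The corresponding sets $Q_1$ cover all good points, and the sets $Q_2$ have overlap at most $C_n$, a number depending only on $n$.

We choose $\eta$ so that $4\eta^2C_n\le1$. Summing \eqref{eq:box} and absorbing the finite quantity $\frac12\|w\|^2$ gives
\[
\|w\|\le CR_*^{-K}(1+\|H\|_{R,\lambda}),
\]
uniformly in $\iota$. Let $\iota\to0$. Over $\Omega_{\lambda'}$ we have $e^\sigma\le R'/2t$, and hence
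\[
e^{-K\sigma-e^\sigma}\ge(R'/2t)^{-K}e^{-R'/2t}\ge e^{-R'/t}/K!.
\]
This proves the claim.
\end{proof}

\subsection{Comparison of the Coefficients}\label{sub:compare}

This is the only step that uses the normal form. For $0<R<1$ put $d(R)=(\log(1/R))^{-1/2}$.

\begin{prop}\label{prop:compare}
For all positive integers $p$ and $K$ there is $\hat R>0$, independent of $D$, with the following property. If $R\le\hat R$, $L/4\le\lambda\le L$ and $\|H\|_{R,\lambda}\le R^{-p}$, then the coefficients of $P_2-P_1$ have norm at most $R^{3/4}$ in $C^K(\Omega_{\lambda-d(R)})$.
\end{prop}

\begin{proof}
Write $d=d(R)$. By the normal form and \eqref{eq:data},
\[
P_2-P_1=\sum_{|\alpha|\le2}q_\alpha(x)\partial_{x'}^\alpha,\qquad q_\alpha=0\ \text{ for }x_n\le0,
\]
and
\[
\mathcal P:=P_{2,x}-P'_{1,y}=-2\partial_{z_n}\partial_{m_n}+\mathcal T,
\]
where $\mathcal T$ differentiates only in $z'$ and $m'$. Transposes, marked by $\top$, refer to the pairing $\langle H,\Psi\rangle=\int\tr(H\Psi)\,dx\,dy$.

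Fix $\alpha$ and a matrix valued $f\in C_0^\infty(\Omega_{\lambda-d/2})$. On the hyperplane $z_n=0$ define
\[
\Psi_0(z',m)=f(x)\,\frac{(y'-x')^\alpha}{\alpha!}\,\chi(z'/d),
\]
where $\chi=1$ near $0$ and $\chi$ is supported in the ball of radius $1/10$. Then $v(m)<\lambda$ on $\supp\Psi_0$. Let $J=2p+4$. For $0\le j<J$ define $\Psi_{j+1}(z',m)$ as the solution, vanishing for large $m_n$, of
\[
2(j+1)\partial_{m_n}\Psi_{j+1}=\frac1{j!}\,\partial_{z_n}^j\mathcal T^\top\Big(\sum_{i\le j}z_n^i\Psi_i\Big)\Big|_{z_n=0}.
\]
Since $v$ increases with $m_n$, all the $\Psi_j$ are supported in $\{v<\lambda\}$. By construction, $\mathcal P^\top\sum_{j\le J}z_n^j\Psi_j$ vanishes to order $J$ at $z_n=0$. Put
\[
\Psi=\chi_1(m_n)\chi_2(z_n)\sum_{j\le J}z_n^j\Psi_j,
\]
where $\chi_1=0$ for $m_n\le-0.9$, $\chi_1=1$ for $m_n\ge-0.6$, and $\chi_2\in C_0^\infty(\R)$ equals $1$ near $0$. Then $\Psi\in C_0^\infty(\R^n\times\Omega_\lambda)$ and $\mathcal P^\top\Psi=\Theta_1+\Theta_2$, where $\Theta_2$ is the term containing $\chi_1'$. It is supported in $\{m_n<-1/2\}$. With $M=d^{-l}\|f\|_{C^l}$ and a suitable $l=l(J,n)$, we have
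\[
|\Psi|\le CM,\qquad |\Theta_1|\le CM|z|^J,\qquad \|\Theta_2\|_{C^{n+2}}\le CM.
\]

Let $H_R=R^{-1}\int_R^{2R}H\,dt$, and let $\mathbf 1=\delta(x-y)I$ be the kernel of the identity. By \eqref{eq:H1},
\[
|\langle H_R,\Theta_1+\Theta_2\rangle|=|\langle\mathcal PH_R,\Psi\rangle|\le CMR.
\]
By the Cauchy--Schwarz inequality,
\[
|\langle H_R,\Theta_1\rangle|\le CMR^{J/2-1}\|H\|_{R,\lambda}\le CMR.
\]
By \eqref{eq:H4} and \eqref{eq:identity}, $|\langle H_R-\mathbf 1,\Theta_2\rangle|\le CMR$. Finally, $\langle\mathbf 1,\Theta_1\rangle=0$. Together these give $|\langle\mathcal P\mathbf 1,\Psi\rangle|\le CMR$.

Now $\mathcal P\mathbf 1$ is the kernel of $P_2-P_1$, which has no normal derivatives. So the pairing involves only $\Psi_0$, and it equals $\int\tr(q_\alpha f)\,dx$. We have proved that
\[
\Big|\int\tr(q_\alpha f)\,dx\Big|\le CRd^{-l}\|f\|_{C^l},\qquad f\in C_0^\infty(\Omega_{\lambda-d/2}).
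\]

Define $s$ by $s^{n+l+K}=R^{1/8}$ and put $k=8(n+l+K)$. Take a compactly supported mollifier whose moments of orders $1,\dots,k$ vanish. Scale it to width $s$ and center it at a point $x\in\Omega_{\lambda-d}$ with $x_n\ge0$. Since $s/d\to0$ as $R\to0$, its derivatives, multiplied by constant matrices, are allowed as $f$. Each derivative of $q_\alpha$ is bounded independently of $D$. Hence, for $|\beta|\le K$,
\[
|\partial^\beta q_\alpha(x)|\le CRd^{-l}s^{-n-l-K}+Cs^k\le Cd^{-l}R^{7/8}.
\]
This is $o(R^{3/4})$ as $R\to0$.
\end{proof}

\subsection{The Iteration}\label{sub:iteration}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The constants are chosen in the order $R_0$, $\nu$, $p$, $D$.

\emph{Choice of $R_0$.} Let $K$ and $\delta$ be given by Proposition \ref{prop:gain} for $\bar\eps=1$. For small $R$, $d=d(R)$ and $L/4\le\lambda\le L$, consider
\[
\psi=\frac65\log R+\frac1{5d(\lambda-v)},\qquad R_*=R^{6/5}.
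\]
Since $d^{-2}=\log(1/R)$, we have $e^\psi\le R^{11/10}$ in $\Omega_{\lambda-2d}$. At a point $m_0$ as in condition (b), the number $\vartheta=\lambda-v(m_0)$ lies in $[d,1]$, and $\ell=5d\vartheta^2/|\nabla v(m_0)|$. Thus $d^3\le\ell\le5d\vartheta$. For small $R$ we get $\sqrt R\le\ell\le1$, and $\lambda-v\ge\vartheta/2$ on $\overline B(m_0,2\ell)$. On this ball, for $|\alpha|\ge2$,
\[
\ell^{|\alpha|}|\partial^\alpha\psi|\le C_\alpha(d\vartheta^2)^{|\alpha|}d^{-1}\vartheta^{-1-|\alpha|}\le C_\alpha d,
\]
with universal $C_\alpha$. So there is a universal $R_0\in(0,1)$ such that Proposition \ref{prop:gain} gives, for all $R\le R_0$,
\begin{equation}\label{eq:step}
\|g_1-g_2\|_{C^K(\Omega_\lambda)}\le R^{3/4}\ \Longrightarrow\ \|H\|_{R^{21/20},\,\lambda-2d(R)}\le C_1R^{-2K}(1+\|H\|_{R,\lambda}).
\end{equation}
Define
\[
R_{j+1}=R_j^{21/20},\qquad d_j=d(R_j),\qquad \lambda_0=L/2,\qquad \lambda_{j+1}=\lambda_j-3d_j.
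\]
The $d_j$ decrease geometrically. We decrease $R_0$ so that $\lambda_j\ge L/4$ for all $j$.

\emph{Choice of $\nu$.} Take a universal $s\ge40/L$ with $2e^{-sL/4}\le R_0$. We apply Proposition \ref{prop:gain} with
\[
\bar\eps=3s,\qquad R=1,\qquad \lambda=L,\qquad \psi=s(v-3L/4),\qquad R_*=e^{-2s}.
\]
Here $1/3s\le\ell\le1/s$, and the points in (b) satisfy $v\le3L/4$. The second derivatives of $\psi$ are at most $2s\nu$, and the higher ones vanish. So (b) holds for a sufficiently small universal $\nu$, which we now fix. Condition (a) holds for small $D$. Since $\|H\|_{1,L}\le C$, we obtain $\|H\|_{R_0,\lambda_0}\le C_0$, with $C_0$ independent of $D$.

\emph{Choice of $p$ and $D$.} Take an integer $p\ge40K$ so large that $C_0\le R_0^{-p}$ and $2C_1\le R_0^{2K-p/20}$. Let $\hat R$ be given by Proposition \ref{prop:compare} for $p$ and $K$. Fix $D$ so small that all the preceding statements hold and that the coefficients of $P_2-P_1$ have norm at most $\hat R^{3/4}$ in $C^K(\R^n)$.

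We claim that $\|H\|_{R_j,\lambda_j}\le R_j^{-p}$ for all $j$. This holds for $j=0$. If it holds for $j$, then
\begin{equation}\label{eq:small}
\text{the coefficients of $P_2-P_1$ have norm at most $R_j^{3/4}$ in $C^K(\Omega_{\lambda_j-d_j})$.}
\end{equation}
Indeed, this follows from Proposition \ref{prop:compare} if $R_j\le\hat R$, and from the choice of $D$ otherwise. Now \eqref{eq:step}, with $\lambda=\lambda_j-d_j$, gives
\[
\|H\|_{R_{j+1},\lambda_{j+1}}\le2C_1R_j^{-2K-p}\le R_j^{-21p/20}=R_{j+1}^{-p}.
\]
So the claim and \eqref{eq:small} hold for all $j$. Since $R_j\to0$, we conclude that $P_1=P_2$ in $\Omega_{L/4}$.
\end{proof}

\section{Global Recovery of the Geometry and the Lower Order Terms}\label{sec:global}

We return to the setting of Hypothesis \ref{hyp}. We first extend local identifications of the two operators to balls of a definite size, and then glue them.

\subsection{Extension of Local Equivalences}

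An \emph{equivalence} on an open set $O\subset N_1$ is a bundle isomorphism $U$ from $E_1|_O$ onto the restriction of $E_2$ to an open set, such that $P_1U^*=U^*P_2$. The operator $P_j$ determines $g_j$, $\nabla_j$ and $V_j$. Hence $U$ covers an isometry $\Phi$ and preserves the connections and the potentials. In particular, on a connected set $U$ is determined by its germ at one point.

Let $U$ and $\tilde U$ be equivalences near $p$ and $\tilde p$. We say that the germs $(U,p)$ and $(\tilde U,\tilde p)$ are \emph{$\tau$-matched} if the kernels of $S_1(t)$ and $U^*S_2(t)(\tilde U^*)^{-1}$ agree near $(-\tau,\tau)\times\{p\}\times\{\tilde p\}$. By Hypothesis \ref{hyp}, any two germs of $U_0$ are $2T$-matched.

\begin{lem}\label{lem:transport}
Let $(U,p)$ and $(\tilde U,\tilde p)$ be $\tau$-matched. Suppose that $U$ is an equivalence on $B(p,\rho)$, where $\rho$ is at most the injectivity radius at $p$. Then $(U,x)$ and $(\tilde U,\tilde p)$ are $(\tau-d_{g_1}(x,p))$-matched for every $x\in B(p,\rho)$. The corresponding statement holds for the second germ.
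\end{lem}

\begin{proof}
Let $\tau'<\tau$. Pair the difference of the two kernels in $y$ with a test section supported sufficiently close to $\tilde p$. The result is a smooth solution of $(\partial_t^2+P_1)u=0$ in $\R\times B(p,\rho)$ that vanishes near $(-\tau',\tau')\times\{p\}$. Apply Theorem \ref{thm:uc} and let $\tau'\to\tau$. For the second germ, pair in $x$ and use $P_1'$.
\end{proof}

\begin{lem}\label{lem:ball}
Let $(U,p)$ be $\tau$-matched with itself. Let $\rho<\tau/2$ be smaller than the injectivity radii at $p$ and $\Phi(p)$. Then the germ extends to an equivalence on $B(p,\rho)$.
\end{lem}

\begin{proof}
Extend $\Phi$ to $B(p,\rho)$ as $\exp_{\Phi(p)}\circ\, d\Phi_p\circ\exp_p^{-1}$, and extend $U$ by parallel transport along radial geodesics in both bundles. The extension agrees with the given germ near $p$. We use it to regard $P_1$ and $P_2$ as operators on the same bundle over $B(p,\rho)$.

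Let $\rho_0\in(0,\rho]$ be the largest radius such that $P_1=P_2$ in $B(p,\rho_0)$, and suppose that $\rho_0<\rho$. Two applications of Lemma \ref{lem:transport} show that $W_1=W_2$ over $B(p,\rho_0)\times B(p,\rho_0)$ for $|t|<\tau-2\rho_0$.

Near a point of $\partial B(p,\rho_0)$ take angular coordinates $x'$, the coordinate $x_n=d_{g_1}(\cdot,p)-\rho_0$, and a radially parallel frame. By construction these are polar coordinates for both metrics, and the frame is radially parallel for both connections. Put $\varrho_j=\det(g_{j,ab})^{1/4}$. The terms of $P_j$ that contain $\partial_{x_n}$ are $-\partial_{x_n}^2-2(\partial_{x_n}\log\varrho_j)\partial_{x_n}$. So $\varrho_jP_j\varrho_j^{-1}$ is in normal form.

Since $\varrho_1=\varrho_2$ for $x_n<0$, Theorem \ref{thm:local} shows that the conjugated operators agree near the point. Then $g_1=g_2$ there, hence $\varrho_1=\varrho_2$, and hence $P_1=P_2$. As the sphere is compact, this contradicts the choice of $\rho_0$.
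\end{proof}

\subsection{Gluing of the Local Equivalences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma$ be a piecewise smooth path in $N_1$ of length $\ell<T$ that starts at $p\in\cX_1$. By completeness there is $\rho\in(0,T-\ell)$ smaller than the injectivity radius at all points of $\overline B(p,\ell)\subset N_1$ and $\overline B(\phi(p),\ell)\subset N_2$. We continue the germ of $U_0$ along $\gamma$ in steps shorter than $\rho$. By Lemma \ref{lem:transport}, the germ reached after length $s$ is $(2T-2s)$-matched with itself. Its image point lies in $\overline B(\phi(p),s)$. So Lemma \ref{lem:ball} provides the next step. Let $(U_\gamma,x_\gamma)$ be the final germ, and let $\Phi_\gamma$ be the map that it covers.

Let $\tilde\gamma$ be a second such path, of length $\tilde\ell$. The two initial germs are $2T$-matched. Applying Lemma \ref{lem:transport} along both paths, we find that the final germs are $(2T-\ell-\tilde\ell)$-matched. This number is positive, so we may differentiate the kernels at $t=0$. By \eqref{eq:S},
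\[
U_{\tilde\gamma}^*f=U_\gamma^*f\quad\text{in a fixed neighborhood of }x_\gamma
\]
for all sections $f$ supported sufficiently close to $\Phi_{\tilde\gamma}(x_{\tilde\gamma})$, where the left side is extended by zero. Take $f$ nonzero at that point and with arbitrarily small support. We see that
\[
x_\gamma=x_{\tilde\gamma}\quad\text{if and only if}\quad\Phi_\gamma(x_\gamma)=\Phi_{\tilde\gamma}(x_{\tilde\gamma}).
\]
In this case the identity above also shows that the two germs are equal.

Every point of $N_1(T)$ is the endpoint of such a path. The germs therefore define an equivalence $U$ on $N_1(T)$ that extends $U_0$ and covers an injective local isometry $\Phi\colon N_1(T)\to N_2(T)$. To see that $\Phi$ is onto, continue $U_0^{-1}$ in the same way along a path of length less than $T$ from $\cX_2$ to a given point of $N_2(T)$. The inverse germs continue $U_0$ along a path of the same length in $N_1$, so the point lies in the image of $\Phi$. Finally, $U$ is unique because every component of $N_1(T)$ meets $\cX_1$.
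\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
For trivial line bundles we have $U^*u=\kappa\,(u\circ\Phi)$ with a nonvanishing function $\kappa$ that equals $1$ on $\cX_1$. The equality of the connections reads $d+iA_1=\kappa(d+i\Phi^*A_2)\kappa^{-1}$, which is the stated relation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
By assumption, the operators
\[
P_1=\begin{pmatrix}P&q\\0&P\end{pmatrix},\qquad P_2=\begin{pmatrix}P&0\\0&P\end{pmatrix}
\]
on $E\oplus E$ satisfy Hypothesis \ref{hyp} with $U_0=I$. They have the same metric and the same connection. The isometry $\Phi$ of Theorem \ref{thm:main} is the identity on $\cX$, and hence on $N(T)$. Then $U$ is parallel and equals $I$ on $\cX$, so $U=I$ on $N(T)$. Thus $P_1=P_2$ there, which means that $q=0$.
\end{proof}

\end{document}
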